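\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cJ}{\mathcal J}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{\bf\Large Limiting spectra of randomly weighted sparse digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

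\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the adjacency matrix of an arbitrary digraph with $N$ vertices and bounded average degree, carrying independent H\"older continuous weights on its edges or an independent H\"older continuous potential on its vertices. For $z\neq0$ and small $\eta>0$ we prove that, with probability exponentially close to one and uniformly in the graph,
\[
\frac1N\log|\det(X-z)|=\inf_T\frac1{2N}\E\log\det\big(\eta^2+|T^{-1}(X-z)T|^2\big)+O\bigg(\frac{\log\log\eta^{-1}}{\log\eta^{-1}}\bigg),
\]
where $T$ runs over the deterministic positive diagonal matrices. Diagonal similarity is thus the only obstruction to Girko's Hermitization.

We deduce that the eigenvalue distribution converges to the Brown measure of the local limit for all locally convergent sequences of symmetric digraphs, vertex-transitive digraphs or expanders of bounded degree. With random phases on the edges, every locally tree-like sequence of $d$-regular digraphs obeys the oriented Kesten--McKay law. For domains of $\Z^D$ with open boundary we identify a different limit. As the disorder tends to zero, it reduces to the amoeba formula predicted in the theory of the non-Hermitian skin effect.
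\end{abstract}

\section{Introduction}

Let $A$ be the adjacency matrix of a digraph on $N$ vertices. More generally, $A$ may be any deterministic complex $N\times N$ matrix, and the edges are then its nonzero entries. We add disorder to $A$ in one of two ways:
\[
\text{(W)}\quad X_{ij}=A_{ij}\,\xi_{ij},\qquad\qquad
\text{(P)}\quad X=A+\diag(\xi_1,\dots,\xi_N).
\]
The weights $\xi_{ij}$ and the potentials $\xi_i$ are independent copies of a fixed real or complex random variable $\xi$. We assume throughout that, for some $K_0>0$ and $\alpha\in(0,1]$,
\begin{equation}\label{holder}
\E|\xi|^2<\infty,\qquad \sup_{w\in\C}\P(|\xi-w|\le t)\le K_0t^{\alpha}\quad\text{for all }t>0 .
\end{equation}
Real and complex Gaussians qualify, as do the uniform laws on an interval and on an arc of the unit circle. We do not require $\xi$ to be centered. Our object is the empirical eigenvalue distribution $\mu_X=N^{-1}\sum_i\delta_{\lambda_i(X)}$.

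For undirected graphs, the eigenvalue distribution is determined by the local structure. For instance, McKay \cite{McK} showed that \emph{every} locally tree-like sequence of $d$-regular graphs has the same limiting spectrum. This principle fails for digraphs. A long directed cycle and a long directed path look alike near almost every vertex, but the first has its eigenvalues on the unit circle and the second is nilpotent. It is a basic problem to decide when the spectrum of a sparse digraph is local, and what it is otherwise.

Much is known when the graph is itself a mean-field random graph. The Erd\H os--R\'enyi digraph obeys the circular law when its mean degree diverges \cite{TV,RT}. For degrees at least $N^{\tau}$, He \cite{He} determined its spectral radius and its microscopic edge statistics. At constant mean degree, Sah, Sahasrabudhe and Sawhney \cite{SSS} proved that a limiting law exists, and the spectral edge is studied in \cite{CZ}. He and Huang \cite{HH} proved the oriented Kesten--McKay law for the uniformly random $d$-regular digraph with $d$ fixed. These results rely on the randomness of the graph.

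For a prescribed graph, the case of diverging degree was settled recently for continuous entries. After work of Han \cite{Han1,Han2} on band matrices, Han and Song \cite{HS} proved the circular law for every doubly stochastic variance profile whose largest entry tends to zero, under a Dini condition on the entries. For a prescribed graph of \emph{bounded} degree, the limit depends on the graph and on the law of $\xi$. Goldsheid and Khoruzhenko \cite{GK1,GK2} solved the tridiagonal case with transfer matrices. We are not aware of a method for general graphs.

The difficulty lies in Girko's Hermitization, which recovers $\mu_X$ from $\log|\det(X-z)|$. For fixed $\eta>0$, the regularized quantity $\log\det(\eta^2+|X-z|^2)$ is local. To remove $\eta$ one needs to control the small singular values of $X-z$, and the directed path shows that on a general graph no such control exists. The path also suggests a remedy, since it is diagonally similar to a matrix of arbitrarily small norm. For a matrix $B$ and $u\in\R^N$ we set
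\[
B^u_{ij}=B_{ij}\,\e^{u_j-u_i}.
\]
This is the imaginary gauge transformation of Hatano and Nelson \cite{HN}, and we call $u$ a \emph{gauge}. It preserves the eigenvalues and changes the singular values. With $B=X-z$, define
\begin{equation}\label{F}
F_\eta(u)=\frac12\,\E\log\det\big(\eta^2+(B^u)^*B^u\big).
\end{equation}
This is a convex function of $u$, and clearly $\E\log|\det B|\le F_\eta(u)$ for all $u$. Our first result says that the best of these bounds is sharp, on every graph.

\begin{theorem}\label{thm:main}
Fix $z\neq0$ and $\Delta\ge1$. In the model {\rm(W)}, assume that $A$ has at most $\Delta N$ nonzero entries. In the model {\rm(P)}, let $A$ be arbitrary. There are constants $C,c,\eta_0>0$, depending only on $z$, $\Delta$ and the law of $\xi$, such that for all $N$ and all $\eta\in(0,\eta_0]$,
\begin{equation}\label{main}
0\le\inf_{u\in\R^N}F_\eta(u)-\E\log|\det(X-z)|\le CN\,\frac{\log\log\eta^{-1}}{\log\eta^{-1}} .
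\end{equation}
Moreover, for all $\delta\in(0,1]$,
\begin{equation}\label{conc}
\P\Big(\big|\log|\det(X-z)|-\E\log|\det(X-z)|\big|\ge\delta N\Big)\le2\e^{-c\delta^2N}.
\end{equation}
\end{theorem}

The error per vertex in \eqref{main} does not depend on $N$. The limiting spectrum is therefore determined by a convex minimization at fixed $\eta$, followed by the limit $\eta\downarrow0$. The remaining results solve this problem in the main classes of examples.

A sequence of digraphs $G_n$ \emph{converges locally} to a random rooted digraph $(G,o)$ if, for each $r$, the ball of radius $r$ around a uniformly chosen vertex converges in law to the ball around $o$. Distances and cycles are taken in the underlying undirected multigraph. Define $X$ on $G$ by (W) or (P). Let $\nu_z$ be the expected spectral measure, at the vector $\delta_o\oplus0$, of
\begin{equation}\label{herm}
H(z)=\begin{pmatrix}0&X-z\\X^*-\bar z&0\end{pmatrix},
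\qquad\text{and set}\qquad U(z)=\int\log|t|\,\nu_z(\dd t).
\end{equation}
The measure $(2\pi)^{-1}\nabla^2U$ is the \emph{Brown measure} of the limit \cite{Brown,HaSch,BC}. A digraph is \emph{$d$-regular} if all its in- and out-degrees equal $d$. A sequence is \emph{locally tree-like} if its local limit is a tree.

\begin{theorem}\label{thm:brown}
Let $G_n$ be a locally convergent sequence of digraphs with $N=N_n\to\infty$ vertices, uniformly bounded degrees, and no loops or multiple edges. Let $X_n$ be obtained from the adjacency matrix of $G_n$ by {\rm(W)} or {\rm(P)}. Then $\mu_{X_n}$ converges weakly in probability to the Brown measure of the local limit, under any one of the following conditions.
\begin{enumerate}
\item[(i)] $G_n$ is symmetric: $(i,j)$ is an edge whenever $(j,i)$ is.
\item[(ii)] $G_n$ is vertex-transitive.
\item[(iii)] $G_n$ is an expander: for a fixed $\kappa>0$ and every vertex set $S$, at least $\kappa\min(|S|,|S^c|)$ edges go from $S$ to $S^c$.
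\item[(iv)] $G_n$ is $d$-regular and its girth tends to infinity.
\item[(v)] $G_n$ is $d$-regular and locally tree-like, and the model is {\rm(W)}.
\end{enumerate}
\end{theorem}

In case (i) of the model (W), the two orientations of an edge carry independent weights, so that $X_n$ is neither Hermitian nor symmetric. Case (v) gives a directed version of McKay's theorem.

\begin{corollary}\label{cor:km}
Fix $d\ge2$, and let $G_n$ be any locally tree-like sequence of $d$-regular digraphs as above. In the model {\rm(W)} with $|\xi|=1$, the measure $\mu_{X_n}$ converges weakly in probability to the oriented Kesten--McKay law
\[
\frac{d^2(d-1)}{\pi(d^2-|z|^2)^2}\,\mathbf 1\big(|z|\le\sqrt d\,\big)\,\dd^2z .
\]
\end{corollary}

The phases may be confined to an arbitrarily short arc around $1$. They cannot be omitted, as Remark \ref{rem} shows.

We next turn to a situation where the optimal gauge matters. Let $\Sigma\subset\Z^D$ be a finite set that generates $\Z^D$ as a semigroup, and fix nonzero complex numbers $(a_s)_{s\in\Sigma}$. Let $A_{x,x+s}=a_s$ for $x\in\Z^D$ and $s\in\Sigma$, with all other entries zero, and define $X$ on $\Z^D$ by (W) or (P). For $\gamma\in\R^D$, let $U(z;\gamma)$ be the function \eqref{herm} with $a_s$ replaced by $a_s\e^{\gamma\cdot s}$.

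\begin{theorem}\label{thm:lattice}
Let $\Lambda_n\subset\Z^D$ be finite nonempty sets with $|(\Lambda_n+y)\setminus\Lambda_n|=o(|\Lambda_n|)$ for every $y\in\Z^D$, and let $X_n$ be the restriction of $X$ to $\Lambda_n$. Then $\mu_{X_n}$ converges weakly in probability to
\[
\frac1{2\pi}\nabla^2V,\qquad\text{where}\qquad V(z)=\inf_{\gamma\in\R^D}U(z;\gamma).
\]
\end{theorem}

In particular, the limit does not depend on the shape of the domains. For weak disorder it becomes explicit.

\begin{corollary}\label{cor:amoeba}
In Theorem \ref{thm:lattice}, take the model {\rm(P)} with potential $\sigma\xi$, where the law of $\xi$ is rotation invariant. As $\sigma\downarrow0$, the limiting measure converges weakly to $(2\pi)^{-1}\nabla^2V_0$, where
\[
V_0(z)=\inf_{\gamma\in\R^D}\int_{[0,2\pi]^D}\log\Big|\sum_{s\in\Sigma}a_s\e^{(\gamma+\ii\vartheta)\cdot s}-z\Big|\,\frac{\dd\vartheta}{(2\pi)^D}.
\]
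\end{corollary}

For $D=1$ this is the limit found by Schmidt, Spitzer and Hirschman \cite{ScSp,Hir} for banded Toeplitz matrices. For $D\ge2$ it is the amoeba formula proposed by Wang, Song and Wang \cite{WSW}, who give heuristic and numerical evidence. Corollary \ref{cor:amoeba} proves the formula when the infinite volume limit is taken first and the disorder is removed afterwards.

\begin{remark}\label{rem}
(a) Corollary \ref{cor:km} is false without weights. Arrange $L=k^2$ copies of $\{1,\dots,d\}^k$ in a directed cycle of layers. In $k$ consecutive steps, join $(x_1,\dots,x_k)$ to all the vertices $(x_2,\dots,x_k,y)$ of the next layer. In the other steps use independent random $d$-regular bipartite graphs. As $k\to\infty$, these $d$-regular digraphs are locally tree-like with high probability. The product of the $k$ special steps is the all-ones matrix, so $A^{2L}$ has rank at most $L=Nd^{-k}$. Hence $\mu_A\to\delta_0$.

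(b) Our results do not cover laws with atoms, such as random signs. In particular they do not contain the results of \cite{SSS,HH} on unweighted random digraphs.
\end{remark}

\subsection{Proof outline and new ideas}

\subsubsection*{Principal minors in place of singular values}
We never bound the least singular value of $B=X-z$. Instead we expand $\det(\eta^2+B^*B)$ as a sum of squared minors of $B$, with a factor $\eta^2$ for each deleted row. The \emph{principal} minors are easy to compare with $\det B$, whatever the graph. Restoring a deleted vertex brings in one new independent row, and the fractional moment bound of Aizenman and Molchanov \cite{AM} shows that the determinant is then unlikely to drop by much. The non-principal minors, on the other hand, can be exponentially larger than $\det B$.

\subsubsection*{Removing the other minors by a gauge}
The key step is a deterministic inequality, Proposition \ref{prop:det}. It says that, in a suitable gauge, the sum over all minors is controlled by the sum over the principal ones. The generating polynomial of the squared minors is stable after a change of sign, and we run the capacity induction introduced by Gurvits \cite{Gur}, in the form developed by Anari and Oveis Gharan \cite{AO} and by Straszak and Vishnoi \cite{SV}. That induction applies when each vertex is equally likely to be deleted as a row and as a column. This balance is precisely the optimality condition for the gauge.

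\subsubsection*{A deterministic gauge}
The gauge obtained in this way depends on the disorder, and there are too many gauges for a union bound. We take the union bound over minors instead. The logarithm of each minor is exponentially concentrated, and the entropy of the deleted sets can be absorbed by enlarging $\eta$. This compares $\det(\eta^2+(B^u)^*B^u)$ with a deterministic function for all $u$ at once, and so exchanges the infimum with the expectation.

\subsubsection*{Finding the optimal gauge}
Once the gauge is deterministic, symmetries of the law of $X$ can be used. By convexity they force $u=0$ in cases (i) and (ii) of Theorem \ref{thm:brown}. On an expander, a good gauge is bounded on most vertices. On a regular tree, the derivative of $F_\eta$ pairs the increments of $u$ with a constant current, which has no divergence. On $\Z^D$, averaging over translations makes the gauge linear.

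\subsection*{Organization}
Section \ref{sec:prel} collects notation and standard facts. Section \ref{sec:det} contains the deterministic inequality, and Section \ref{sec:main} the proof of Theorem \ref{thm:main}. Theorem \ref{thm:brown} and Corollary \ref{cor:km} are proved in Section \ref{sec:brown}, and the results on $\Z^D$ in Section \ref{sec:lattice}.

\subsection*{Conventions}
Constants $C,c$ may depend on $z$, on the degree bound and on the law of $\xi$. In Sections \ref{sec:brown} and \ref{sec:lattice} they may also depend on $\kappa$ and $(a_s)$. We write $C_\eta$ for a constant that depends in addition on $\eta$. No constant depends on $N$. We put $[N]=\{1,\dots,N\}$ and often omit the index $n$.

\section{Notations and preliminaries}\label{sec:prel}

Let $B\in\C^{N\times N}$, and let $I,J\subset[N]$ have equal size. We write $B[I,J]$ for the determinant of the matrix obtained by \emph{deleting} the rows $I$ and the columns $J$. The empty determinant equals $1$. Sums over $I,J$ always run over pairs of equal size. Set
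\[
Z_\eta(B)=\det(\eta^2+B^*B),\qquad Y_\eta(B)=\sum_I\eta^{2|I|}\,|B[I,I]|^2 .
\]
With $u(I)=\sum_{i\in I}u_i$, the Cauchy--Binet formula gives
\begin{equation}\label{CB}
Z_\eta(B^u)=\sum_{I,J}\eta^{2|I|}\,|B[I,J]|^2\,\e^{2u(I)-2u(J)} .
\end{equation}
For an edge $e=(i,j)$ we write $B_e=B_{ij}$ and $\nabla_eu=u_j-u_i$. We call $i$ the tail of $e$ and $j$ its head.

\begin{lemma}\label{lem:Z}
\begin{enumerate}
\item[(i)] The function $u\mapsto\log Z_\eta(B^u)$ is convex, and it is unchanged when a constant is added to $u$. If $\|u-v\|_\infty\le K$, then
\[
Z_\eta(B^u)\ge Z_{\eta\e^{-2K}}(B^v)\ge\e^{-4KN}Z_\eta(B^v).
\]
\item[(ii)] Let $B'$ be obtained by deleting the rows and columns in $S\subset[N]$. Then
\[
1\le\frac{Z_\eta(B)}{\eta^{2|S|}Z_\eta(B')}\le\prod_{i\in S}\big(1+\eta^{-2}\|\mathrm{row}_i(B)\|^2\big)\big(1+\eta^{-2}\|\mathrm{col}_i(B)\|^2\big).
\]
\item[(iii)] $|\log Z_\eta(B_1)-\log Z_\eta(B_2)|\le\eta^{-1}\sqrt N\,\|B_1-B_2\|_{\HS}$.
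\item[(iv)] $\log Z_\eta(B)$ is a plurisubharmonic function of the entries of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (iv) are read off from \eqref{CB}. For (ii), set the rows and columns in $S$ to zero, which gives the value $\eta^{2|S|}Z_\eta(B')$. Now restore the rows one at a time, and then the columns. Restoring a vector $b$ is a positive rank one update of $B^*B$ or of $BB^*$, and it multiplies $Z_\eta$ by a factor in $[1,1+\eta^{-2}\|b\|^2]$. Part (iii) follows from the Hoffman--Wielandt inequality for singular values, since $t\mapsto\log(\eta^2+t^2)$ is $\eta^{-1}$-Lipschitz.
\end{proof}

\paragraph{Local limits.}
On a digraph of bounded degree, with $A$ bounded, the operator \eqref{herm} is almost surely essentially self-adjoint on the finitely supported vectors. Indeed, for large $T$ the edges with $|\xi_e|>T$ form finite clusters. Hence $H(z)$ is a bounded perturbation of a direct sum of finite matrices.

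If a sequence of rooted digraphs converges, we may couple the disorder so that it agrees on growing balls around the root. Convergence on a core implies strong resolvent convergence \cite[Theorem VIII.25]{RS}, so the resolvent entries near the root converge. The spectral measures at the root have bounded expected second moments. Consequently, in the setting of Theorem \ref{thm:brown},
\begin{equation}\label{local}
\lim_{n\to\infty}\frac1NF_\eta(0)=U_\eta(z):=\frac12\int\log(\eta^2+t^2)\,\nu_z(\dd t),
\qquad U_\eta(z)\downarrow U(z)\ \text{ as }\eta\downarrow0 .
\end{equation}
In the setting of Theorem \ref{thm:lattice}, the same argument applies to the linear gauge $u(x)=\gamma\cdot x$. It shows that $N^{-1}F_\eta(u)$ converges to the corresponding function $U_\eta(z;\gamma)$, which decreases to $U(z;\gamma)$ as $\eta\downarrow0$.

\paragraph{From determinants to eigenvalues.}
We use the following standard form of Girko's method; see \cite{TV,BC}.

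\begin{lemma}\label{lem:girko}
Suppose that $\E\|X_n\|_{\HS}^2=O(N)$, and that $v_n(z)=N^{-1}\log|\det(X_n-z)|$ converges in probability to a deterministic $V(z)$ for every $z\ne0$. Then $(2\pi)^{-1}\nabla^2V$ is a probability measure, and $\mu_{X_n}$ converges to it weakly in probability.
\end{lemma}

\begin{proof}
Schur's inequality gives $\E\int|\lambda|^2\,\dd\mu_{X_n}=O(1)$. For each disc $\Omega$ we have $\int_\Omega\log^2|z-\lambda|\,\dd^2z\le C_\Omega(1+|\lambda|^2)$. Hence $v_n$ is bounded in $L^2(\P\otimes\dd^2z)$ over $\Omega$, and it converges to $V$ in $L^1$. Since $\mu_{X_n}=(2\pi)^{-1}\nabla^2v_n$, we get vague convergence in probability. The second moment bound gives tightness.
\end{proof}

\paragraph{Stable polynomials.}
A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. We need two classical closure properties. The first follows from Hurwitz's theorem, and the second is the Lieb--Sokal lemma \cite{LS}; see the survey \cite{Wag} for both.

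\begin{lemma}\label{lem:stable}
\begin{enumerate}
\item[(i)] Giving a real value to one variable of a stable polynomial produces a stable polynomial or zero.
\item[(ii)] Let $g+yf$ be stable, where $f$ and $g$ do not depend on $y$ and have degree at most one in the variable $x$. Then $g-\partial_xf$ is stable or zero.
\end{enumerate}
\end{lemma}

\section{An inequality for minors}\label{sec:det}

This section is deterministic. Its purpose is the following comparison between all minors and principal minors.

\begin{proposition}\label{prop:det}
For every $B\in\C^{N\times N}$ and all $\eta,t>0$,
\[
\inf_{u\in\R^N}Z_{t\eta}(B^u)\le(1+t^2)^N\,Y_\eta(B).
\]
\end{proposition}

Replacing $B$ by $B/\eta$, we may assume that $\eta=1$. Write $x^I=\prod_{i\in I}x_i$, and define
\[
p(x,y)=\det\begin{pmatrix}\diag x&B\\-B^*&\diag y\end{pmatrix}=\sum_{I,J}|B[I,J]|^2x^Iy^J .
\]
The second equality follows by taking a Schur complement and applying the Cauchy--Binet formula. Let $h(\beta)=-\beta\log\beta-(1-\beta)\log(1-\beta)$. We shall use the elementary identity
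\begin{equation}\label{entropy}
\inf_{s>0}\frac{1+s}{s^\beta}=\e^{h(\beta)},\qquad\beta\in[0,1].
\end{equation}
The next lemma is a variant of the capacity inequalities of \cite{AO,SV}.

\begin{lemma}\label{lem:cap}
For every $\beta\in[0,1]^N$,
\[
\inf_{x,y\in(0,\infty)^N}\frac{p(x,y)}{\prod_i(x_iy_i)^{\beta_i}}\le\exp\Big(\sum_ih(\beta_i)\Big)\,Y_1(B).
\]
\end{lemma}

\begin{proof}
Set $p_0=p$. Given $p_{k-1}$, write
\[
p_{k-1}=a+bx_k+cy_k+dx_ky_k,
\]
where $a,b,c,d$ are polynomials in the variables of index larger than $k$, and put $p_k=a+d$. This keeps the terms in which $k$ lies in both or in neither of $I$ and $J$. Therefore $p_N=Y_1(B)$. Each $p_k$ has nonnegative coefficients, and it is nonzero because of the term $I=J=[N]$.

We claim that $p_k(x,-y)$ is stable for every $k$. Up to sign, $p_0(x,-y)$ is the determinant of a Hermitian matrix plus $\diag(x,y)$, so it is stable. For the induction step, apply Lemma \ref{lem:stable}(ii) to $(a+bx_k)-y_k(c+dx_k)$, with the signs of the other $y$-variables reversed. It yields $a+bx_k+d$. Setting $x_k=0$ proves the claim.

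Now give positive values to the variables of index larger than $k$, so that $a,b,c,d$ are nonnegative numbers. By Lemma \ref{lem:stable}(i), the polynomial $a+bx-cy-dxy$ in two variables is stable or zero. This forces
\[
bc\le ad .
\]
Otherwise, for $\im x>0$, the root $y=(a+bx)/(c+dx)$ would have $\im y=(bc-ad)\im x/|c+dx|^2>0$. It follows that for each $s>0$,
\[
\inf_{x,y>0,\ xy=s}(a+bx+cy+dxy)=a+ds+2\sqrt{bcs}\le\big(\sqrt a+\sqrt{ds}\,\big)^2\le(a+d)(1+s).
\]
By \eqref{entropy},
\[
\inf_{x_k,y_k>0}\frac{p_{k-1}}{(x_ky_k)^{\beta_k}}\le\e^{h(\beta_k)}p_k .
\]
Divide by $\prod_{i>k}(x_iy_i)^{\beta_i}$ and take the infimum over the remaining variables. Chaining the resulting inequalities for $k=1,\dots,N$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Let $\pi$ range over the probability measures on the pairs $(I,J)$ with $B[I,J]\ne0$. Put
\[
\beta_i(\pi)=\pi(i\in I),\qquad\beta_i'(\pi)=\pi(i\in J),\qquad
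\mathcal S(\pi)=\sum_{I,J}\pi(I,J)\log\frac{|B[I,J]|^2}{\pi(I,J)} .
\]
For positive $x,y$, the Gibbs variational principle reads
\begin{equation}\label{gibbs}
\log p(x,y)=\max_\pi\Big\{\mathcal S(\pi)+\sum_i\beta_i(\pi)\log x_i+\sum_i\beta_i'(\pi)\log y_i\Big\}.
\end{equation}
By \eqref{CB}, $Z_t(B^u)$ is the value of $p$ at $x_i=t\e^{2u_i}$, $y_i=t\e^{-2u_i}$. At this point the expression in braces is affine in $u$. It is also continuous and concave in $\pi$, which ranges over a compact simplex. By the minimax theorem we may exchange $\inf_u$ and $\max_\pi$. The infimum over $u$ is $-\infty$ unless $\beta(\pi)=\beta'(\pi)$. Hence there is a $\pi$ with $\beta(\pi)=\beta'(\pi)=:\beta$ such that
\[
\inf_u\log Z_t(B^u)=\mathcal S(\pi)+\sum_i\beta_i\log t^2 .
\]
For this $\pi$, \eqref{gibbs} shows that $p(x,y)\ge\e^{\mathcal S(\pi)}\prod_i(x_iy_i)^{\beta_i}$ for all positive $x,y$. Lemma \ref{lem:cap} then gives $\mathcal S(\pi)\le\log Y_1(B)+\sum_ih(\beta_i)$. Finally, $h(\beta_i)+\beta_i\log t^2\le\log(1+t^2)$ by \eqref{entropy}.
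\end{proof}

\section{The variational formula}\label{sec:main}

In this section $B=X-z$, and we adopt the assumptions of Theorem \ref{thm:main}. Section \ref{sec:frac} compares $Y_\eta(B)$ with $|\det B|^2$, and Section \ref{sec:conc} shows that each minor is concentrated. We combine these estimates with Proposition \ref{prop:det} in Section \ref{sec:proofmain}. Put $\theta=\alpha/4$. Integrating \eqref{holder} gives
\begin{equation}\label{negmom}
\sup_{w\in\C}\E|\xi-w|^{-2\theta}\le C .
\end{equation}

\subsection{Principal minors}\label{sec:frac}

\begin{lemma}\label{lem:frac}
We have $\E\log|\det B|\ge-CN$ and, for all $\eta>0$,
\[
\E\log\frac{Y_\eta(B)}{|\det B|^2}\le C\eta^\theta N .
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We find numbers $K_i$ with $\sum_iK_i\le CN$ such that, for every deterministic $v\in\C^N$ with $v_i\ne0$,
\begin{equation}\label{onerow}
\E|v_i/\ell|^\theta\le K_i,\qquad\text{where }\ell=\sum_jB_{ij}v_j .
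\end{equation}
In the model (P) we have $\ell=v_i(\xi_i-w)$ with $w$ deterministic, so \eqref{negmom} applies.

In the model (W) we have $\ell=-zv_i+\sum_jg_j\xi_{ij}$, where $g_j=A_{ij}v_j$ and the sum runs over the $d_i$ indices with $A_{ij}\neq0$. If all the $g_j$ vanish, then $|v_i/\ell|=1/|z|$. Otherwise let $g_k$ have the largest modulus. Then
\[
|zv_i/\ell|\le1+|g_k/\ell|\sum_j|\xi_{ij}| .
\]
Conditioning on all variables but $\xi_{ik}$, we get $\E|g_k/\ell|^{2\theta}\le C$ from \eqref{negmom}. By the Cauchy--Schwarz inequality, \eqref{onerow} holds with $K_i=C(1+d_i)$.

\emph{Step 2.} Let $I=\{i_1,\dots,i_k\}$ and $I_l=\{i_{l+1},\dots,i_k\}$, so that $I_0=I$ and $I_k=\emptyset$. Expanding along the row $i_l$, we can write
\[
B[I_l,I_l]=\sum_jB_{i_lj}v_j,\qquad v_{i_l}=B[I_{l-1},I_{l-1}],
\]
where $v$ does not depend on that row. Starting from the empty matrix, \eqref{onerow} shows that all principal minors are almost surely nonzero. The minors $B[I_m,I_m]$ with $m<l$ do not involve the row $i_l$. We write $B[I,I]/\det B$ as a telescoping product and integrate over the rows $i_k,i_{k-1},\dots,i_1$ in this order. This gives
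\[
\E\big|B[I,I]/\det B\big|^\theta\le\prod_{i\in I}K_i .
\]
The case $I=[N]$ and Jensen's inequality prove the first claim. Since $\theta/2\le1$,
\[
\E\bigg(\frac{Y_\eta(B)}{|\det B|^2}\bigg)^{\theta/2}\le\sum_I\eta^{\theta|I|}\prod_{i\in I}K_i=\prod_i(1+\eta^\theta K_i)\le\e^{C\eta^\theta N}.
\]
Jensen's inequality gives the second claim.
\end{proof}

\subsection{Concentration of minors}\label{sec:conc}

\begin{lemma}\label{lem:conc}
Let $P$ be a nonzero polynomial in independent copies $\xi_1,\dots,\xi_m$ of $\xi$, of degree at most one in each. Then $\log|P|$ is integrable, and
\[
\E\exp\big(\lambda(\log|P|-\E\log|P|)\big)\le\e^{C\lambda^2m}\qquad\text{for }|\lambda|\le\theta/2 .
\]
The constant does not depend on $P$.
\end{lemma}

\begin{proof}
For $(a,b)\neq(0,0)$ put $L=\log|a+b\xi|-\log\max(|a|,|b|)$. If $b=0$ then $L=0$. Otherwise
\[
\e^L\le1+|\xi|,\qquad\e^{-L}\le1+\frac{1+|\xi|}{|\xi+a/b|}.
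\]
By \eqref{negmom} and the Cauchy--Schwarz inequality, $\E\e^{\theta|L|}\le C$ uniformly in $a,b$. Integrability of $\log|P|$ follows by induction on $m$.

Let $f=\log|P|$, and let $\E_k$ denote integration over $\xi_k$ alone. For almost all values of the other variables, $P=a+b\xi_k$ with $(a,b)\ne(0,0)$. Hence $\E_k\e^{\theta|f-\E_kf|}\le C$. The increments of the Doob martingale of $f$ are $D_k=\E[f-\E_kf\mid\xi_1,\dots,\xi_k]$. By Jensen's inequality, $\E[\e^{\theta|D_k|}\mid\xi_1,\dots,\xi_{k-1}]\le C$. For $|\lambda|\le\theta/2$ we have $\e^{\lambda x}\le1+\lambda x+C\lambda^2\e^{\theta|x|}$. Thus $\E[\e^{\lambda D_k}\mid\xi_1,\dots,\xi_{k-1}]\le\e^{C\lambda^2}$, and we conclude by iterating over $k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

Each minor $B[I,J]$ is a polynomial in at most $\Delta N$ copies of $\xi$, of degree at most one in each. Lemma \ref{lem:conc} for $\det B$ and Chernoff's bound give \eqref{conc}. The lower bound in \eqref{main} holds because $Z_\eta(B^u)\ge|\det B|^2$.

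For the upper bound, let $\mathcal K$ be the set of pairs $(I,J)$ for which $B[I,J]$ is not the zero polynomial. On $\mathcal K$ put $\varphi(I,J)=\E\log|B[I,J]|$. Let $\lambda\in(0,\theta/2]$ and $L=\lambda^{-4/\lambda}$, and define
\[
\Xi^\pm=\max_{(I,J)\in\mathcal K}\Big\{\pm\big(\log|B[I,J]|-\varphi(I,J)\big)-|I|\log L\Big\}.
\]
Since $L^{-\lambda|I|}=\lambda^{2|I|+2|J|}$, Lemma \ref{lem:conc} yields
\[
\E\e^{\lambda\Xi^\pm}\le\e^{C\lambda^2N}\sum_{I,J}\lambda^{2|I|+2|J|}\le\e^{C\lambda^2N}(1+\lambda^2)^{2N}.
\]
Hence $\E\,\Xi^\pm\le C\lambda N$. Consider the deterministic function
\[
\bar Z(u)=\sum_{(I,J)\in\mathcal K}(L\eta)^{2|I|}\,\e^{2\varphi(I,J)+2u(I)-2u(J)} .
\]
We compare it with \eqref{CB} term by term. Almost surely, for all $u$ at once,
\[
Z_\eta(B^u)\le\e^{2\Xi^+}\bar Z(u),\qquad\bar Z(u)\le\e^{2\Xi^-}Z_{L^2\eta}(B^u).
\]
In the first inequality, take logarithms, then the expectation, and then the infimum over $u$. In the second, take the infimum before the expectation. We obtain
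\begin{equation}\label{exchange}
2\inf_uF_\eta(u)\le\inf_u\log\bar Z(u)+C\lambda N\le\E\inf_u\log Z_{L^2\eta}(B^u)+C\lambda N .
\end{equation}

Now choose
\[
\lambda=\frac{16\log\log\eta^{-1}}{\log\eta^{-1}} .
\]
For $\eta\le\eta_0$ we have $\lambda\le\theta/2$ and $\log\lambda^{-1}\le\log\log\eta^{-1}$, so that $L^2\le\eta^{-1/2}$. Proposition \ref{prop:det}, with both of its parameters equal to $\eta^{1/4}$, and Lemma \ref{lem:frac} give
\[
\E\inf_u\log Z_{\eta^{1/2}}(B^u)\le\eta^{1/2}N+\E\log Y_{\eta^{1/4}}(B)\le2\,\E\log|\det B|+C\eta^{\theta/4}N .
\]
As $Z_\eta$ is increasing in $\eta$, this and \eqref{exchange} prove \eqref{main}.\qed

\section{Convergence to the Brown measure}\label{sec:brown}

Fix $z\ne0$ and $\eta\in(0,\eta_0]$, where we may assume $\eta_0\le1$. In each case of Theorem \ref{thm:brown} we shall prove that
\begin{equation}\label{goal}
\liminf_{n\to\infty}\frac1N\inf_uF_\eta(u)\ge U(z).
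\end{equation}
This suffices. Indeed, \eqref{local} gives $\limsup N^{-1}\E\log|\det B|\le U(z)$, and $U(z)$ is finite by Lemma \ref{lem:frac}. The matching lower bound follows from \eqref{goal} and \eqref{main} on letting $\eta\downarrow0$. Then \eqref{conc} and Lemma \ref{lem:girko} yield the theorem.

\subsection{Symmetric and transitive digraphs}

In case (i), $B^{\mathsf T}$ has the same law as $B$. Since $(B^u)^{\mathsf T}=(B^{\mathsf T})^{-u}$ and $Z_\eta$ is invariant under transposition, $F_\eta$ is even. An even convex function is minimal at $0$.

In case (ii), $F_\eta(u\circ g)=F_\eta(u)$ for each automorphism $g$. The average of $u\circ g$ over all automorphisms is constant, so convexity again gives $F_\eta(u)\ge F_\eta(0)$. In both cases \eqref{goal} follows from \eqref{local}.

\subsection{An a priori bound on the gauge}

In proving \eqref{goal} we may restrict to gauges with $F_\eta(u)\le F_\eta(0)$. We call these \emph{admissible}.

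\begin{lemma}\label{lem:apriori}
In the setting of Theorem \ref{thm:brown} or Theorem \ref{thm:lattice}, every admissible $u$ satisfies
\[
\sum_e(\nabla_eu)_+\le C_\eta N .
\]
If the digraph is $d$-regular, then $\sum_e\nabla_eu=0$, and hence $\sum_e|\nabla_eu|\le C_\eta N$.
\end{lemma}

\begin{proof}
The degrees are bounded, so the edges with $\nabla_eu>0$ can be split into a bounded number of classes in which any two edges are at distance at least two. Let $M$ be one of these classes. The submatrix of $B^u$ whose rows are the tails of $M$ and whose columns are the heads of $M$ is diagonal, after reordering. Keeping only this minor in \eqref{CB} gives
\[
F_\eta(u)\ge N\log\eta+\sum_{e\in M}\big(\nabla_eu+\E\log|X_e|\big).
\]
We have $\E\log|X_e|\ge-C$ by \eqref{negmom}, and $F_\eta(0)\le CN$ by Jensen's inequality. Summing over the classes proves the first claim. The second holds because each vertex has equal in- and out-degree.
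\end{proof}

We shall combine this lemma with a pigeonhole bound. Let $v_k\ge0$ satisfy $\sum_kv_k\le C_\eta N$, and let $r\ge1$ be an integer. Since $\sum_{l\geq0}2^l\,\#\{k:v_k>2^l\}\le2\sum_kv_k$, there is $K\in[1,2^r]$ with
\begin{equation}\label{pigeon}
K\cdot\#\{k:v_k>K\}\le2C_\eta N/r .
\end{equation}

\subsection{Expanders}

Let $u$ be admissible, and subtract a constant so that its median is zero. In case (iii), counting the edges that leave each sublevel set gives
\[
\sum_e(\nabla_eu)_+\ge\kappa\int_\R\min\big(\#\{i:u_i\le t\},\#\{i:u_i>t\}\big)\,\dd t=\kappa\sum_i|u_i| .
\]
By Lemma \ref{lem:apriori} and \eqref{pigeon}, there is $K\in[1,2^r]$ such that the set $S=\{i:|u_i|>K\}$ satisfies $K|S|\le C_\eta N/r$. Let $B'$ be obtained from $B$ by deleting the rows and columns in $S$, and put $\eta'=\eta\e^{-2K}$. By Lemma \ref{lem:Z}(ii) and (i),
\[
F_\eta(u)\ge|S|\log\eta+\tfrac12\E\log Z_{\eta'}(B').
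\]
The set $S$ is deterministic, and the rows and columns of $B$ have bounded second moments. The upper bound in Lemma \ref{lem:Z}(ii) therefore gives
\[
\tfrac12\E\log Z_{\eta'}(B')\ge F_{\eta'}(0)-|S|\log(1+C/\eta'^2)\ge F_{\eta'}(0)-C_\eta K|S| .
\]
Thus $F_\eta(u)\ge F_{\eta''}(0)-C_\eta N/r$, where $\eta''=\eta\exp(-2^{r+1})$ depends on neither $u$ nor $n$. By \eqref{local}, the left side of \eqref{goal} is at least $U(z)-C_\eta/r$. Let $r\to\infty$.

\subsection{Regular digraphs of large girth}

For a real function $c$ on the edges, let $B(c)$ be obtained from $B$ by multiplying each $X_e$ by $\e^{c_e}$. Put
\[
\Theta(c)=\tfrac12\E\log Z_\eta(B(c)),
\]
so that $F_\eta(u)=\Theta(\nabla u)$. The \emph{current} through the edge $e=(i,j)$ is
\[
\cJ_e=\frac{\partial\Theta}{\partial c_e}(0)=\E\re\big(X_{ij}R_{ji}\big),\qquad R=(\eta^2+B^*B)^{-1}B^* .
\]
The matrix $R$ is a block of $(H(z)-\ii\eta)^{-1}$, and $\|R\|\le\eta^{-1}$.

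\begin{lemma}\label{lem:current}
There is a number $\cJ_*$, depending only on $d,z,\eta$, the model and the law of $\xi$, with the following property. For each $\delta>0$ there is $\rho$ such that $|\cJ_e-\cJ_*|\le\delta$ whenever the $\rho$-neighbourhood of the edge $e$ in a finite $d$-regular digraph is a tree.
\end{lemma}

\begin{proof}
Let $\cJ_*$ be given by the same formula on the $d$-regular directed tree. This tree is edge-transitive, so the choice of edge is irrelevant. Along any sequence of edges whose neighbourhoods converge to the tree, the resolvent convergence of Section \ref{sec:prel} and dominated convergence give $\cJ_e\to\cJ_*$. This is equivalent to the claim.
\end{proof}

In case (iv), Lemma \ref{lem:current} gives $\max_e|\cJ_e-\cJ_*|\to0$. Let $u$ be admissible. By the convexity of $F_\eta$ and Lemma \ref{lem:apriori},
\[
F_\eta(u)-F_\eta(0)\ge\sum_e\cJ_e\nabla_eu=\sum_e(\cJ_e-\cJ_*)\nabla_eu\ge-C_\eta N\max_e|\cJ_e-\cJ_*| .
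\]
This proves \eqref{goal}.

\subsection{Locally tree-like regular digraphs}

In case (v) the current is close to a constant on most edges only, and the gauge could have very large increments on the others. We treat the large increments separately, using the randomness of the weights that sit on them.

\emph{Step 1. Random phases.} Define $\Theta^\circ$, $\cJ^\circ_e$ and $\cJ^\circ_*$ as above, after multiplying the weights by independent uniform phases. The new weights still satisfy \eqref{holder}. By Lemma \ref{lem:Z}(iv), $\Theta^\circ$ is an average of a plurisubharmonic function of $c+\ii\vartheta$ over $\vartheta$. It is therefore convex in $c$.

Since $\Theta^\circ$ stays bounded as $c_e\to-\infty$, convexity gives $\cJ_e^\circ\ge0$. Next let $c$ equal $s\ge0$ on the edges leaving one vertex, and zero elsewhere. Each minor is linear in the row of that vertex, so $\Theta^\circ(c)-s$ is bounded above as $s\to\infty$. By convexity, the currents leaving the vertex add up to at most $1$. Together with Lemma \ref{lem:current}, this shows that
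\begin{equation}\label{range}
0\le\cJ^\circ_*\le1/d,\qquad\sum_e|\cJ^\circ_e-\cJ^\circ_*|=o(N).
\end{equation}

For each fixed $K$ we also have
\begin{equation}\label{phases}
\sup_{\|c\|_\infty\le K}|\Theta(c)-\Theta^\circ(c)|=o(N).
\end{equation}
To see this, first reduce to bounded weights by truncation and Lemma \ref{lem:Z}(iii). Then approximate $\log(\eta^2+x)$ by a polynomial, uniformly on a bounded interval. The diagonal entry at $i$ of a polynomial in $B(c)^*B(c)$ depends only on a ball of fixed radius around $i$. If that ball is a tree, the phases on it can be removed by conjugating with a diagonal unitary matrix, which leaves the entry unchanged. This is the case for all but $o(N)$ vertices, and \eqref{phases} follows.

\emph{Step 2. Large increments.} Let $u$ be admissible and fix $r$. Apply \eqref{pigeon} to the numbers $|\nabla_eu|$. Let $\mathcal B$ be the set of edges with $|\nabla_eu|>K$, and let $S$ be the set of their endpoints. Then $K|S|\le C_\eta N/r$. Put $c_e=\nabla_eu$ for $e\notin\mathcal B$, and $c_e=0$ for $e\in\mathcal B$. Deleting the rows and columns in $S$ from $B^u$ or from $B(c)$ gives the same matrix, which we call $B'$.

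By K\"onig's theorem, the adjacency matrix is a sum of $d$ permutation matrices. Hence there is a set $M\subset\mathcal B$ of edges with distinct tails and distinct heads such that
\begin{equation}\label{matching}
\sum_{e\in M}\nabla_eu\ge\frac1d\sum_{e\in\mathcal B}(\nabla_eu)_+\ge\cJ^\circ_*\sum_{e\in\mathcal B}\nabla_eu .
\end{equation}
The second inequality uses \eqref{range}.

In \eqref{CB}, keep only the pairs for which $S\setminus I$ is the set of tails of $M$ and $S\setminus J$ is the set of heads of $M$. Their sum equals $\eta^{2(|S|-|M|)}\|P\|^2$, where $P$ is the vector with components $\eta^{|I\setminus S|}B^u[I,J]$. This vector is a polynomial of degree at most one in each $\xi_e$, $e\in M$. The coefficient of $\prod_{e\in M}\xi_e$ has squared norm $Z_\eta(B')\prod_{e\in M}\e^{2\nabla_eu}$.

For any vectors $a$ and $b$, projecting on $b$ and using \eqref{negmom} gives $\E\log\|a+\xi b\|\ge\log\|b\|-C$. We apply this once for each edge of $M$. As $|M|\le|S|$, we obtain
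\[
F_\eta(u)\ge\sum_{e\in M}\nabla_eu+\tfrac12\E\log Z_\eta(B')-C_\eta|S|\ge\sum_{e\in M}\nabla_eu+\Theta(c)-C_\eta K|S| .
\]
The last step is Lemma \ref{lem:Z}(ii) for $B(c)$, whose rows and columns have second moments at most $C\e^{2K}$.

\emph{Step 3. Conclusion.} We have $\|c\|_\infty\le2^r$. By \eqref{phases}, the convexity of $\Theta^\circ$ and \eqref{range},
\[
\Theta(c)\ge\Theta^\circ(0)+\sum_e\cJ^\circ_ec_e-o(N)\ge F_\eta(0)+\cJ^\circ_*\sum_{e\notin\mathcal B}\nabla_eu-o(N),
\]
uniformly in $u$. Combining this with Step 2, \eqref{matching} and $\sum_e\nabla_eu=0$, we find
\[
F_\eta(u)\ge F_\eta(0)-C_\eta N/r-o(N).
\]
Letting $n\to\infty$ and then $r\to\infty$ proves \eqref{goal}. The proof of Theorem \ref{thm:brown} is complete.\qed

\begin{proof}[Proof of Corollary \ref{cor:km}]
The local limit is the $d$-regular directed tree. On a tree, weights of modulus one can be removed by conjugating with a diagonal unitary operator, and this does not change $\nu_z$. The adjacency operator of the tree is a sum of $d$ free Haar unitaries. Its Brown measure was computed by Haagerup and Larsen \cite{HL} and has the stated density. Now apply Theorem \ref{thm:brown}(v).
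\end{proof}

\section{Domains of $\Z^D$}\label{sec:lattice}

We write $\Lambda=\Lambda_n$ and $N=|\Lambda|$, and we measure distances in the supremum norm. The proof cuts $\Lambda$ into boxes and then uses convexity to average the gauge over the position of the box.

\subsection{Proof of Theorem \ref{thm:lattice}}

Fix $z\neq0$. The linear gauges give $\limsup N^{-1}\E\log|\det B|\le U_\eta(z;\gamma)$ for all $\eta$ and $\gamma$, and so this upper limit is at most $V(z)$. As at the start of Section \ref{sec:brown}, it remains to prove that for each fixed $\eta\in(0,\eta_0]$,
\begin{equation}\label{goal2}
\liminf_{n\to\infty}\frac1N\inf_uF_\eta(u)\ge V(z).
\end{equation}

\emph{Step 1. Increments.} Let $u$ be admissible, and let $\mathbf e_1,\dots,\mathbf e_D$ be the standard basis. Each of the vectors $\pm\mathbf e_k$ is a sum of elements of $\Sigma$. So there are directed paths of bounded length from $x$ to $x+\mathbf e_k$ and from $x+\mathbf e_k$ to $x$. Choose $r_0\ge\max_{s\in\Sigma}\|s\|_\infty$ such that these paths stay within distance $r_0$ of $x$. The quantity $|u(x+\mathbf e_k)-u(x)|$ is at most the sum of $(\nabla_eu)_+$ along the two paths. By Lemma \ref{lem:apriori},
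\begin{equation}\label{TV}
\sum_{x:\ \dist(x,\Lambda^c)>r_0}|u(x+\mathbf e_k)-u(x)|\le C_\eta N .
\end{equation}

\emph{Step 2. Boxes.} Let $Q=\{0,\dots,\ell-1\}^D$, and let $B_Q$ be the restriction of $X-z$ to $Q$. For $v\in\R^Q$ put
\[
f(v)=\tfrac12\E\log Z_\eta(B_Q^v)-\ell^D\log\eta .
\]
This function is convex and nonnegative. As $x$ runs over a coset of $(\ell+r_0)\Z^D$, no edge joins two of the boxes $Q+x$. Keep those boxes that are contained in $\Lambda$, and delete all other sites by Lemma \ref{lem:Z}(ii). The remaining matrix is block diagonal. Averaging over the cosets, and using translation invariance of the law of $X$, we get
\begin{equation}\label{boxes}
F_\eta(u)\ge N\log\eta+(\ell+r_0)^{-D}\sum_{x:\ Q+x\subset\Lambda}f\big(u(x+\cdot)\big).
\end{equation}

\emph{Step 3. Averaging.} Fix $R\ge\ell+r_0$, and define
\[
w(x)=\min\big\{1,\ R^{-1}(\dist(x,\Lambda^c)-2R)_+\big\},\qquad N_w=\sum_xw(x).
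\]
The function $w$ is $R^{-1}$-Lipschitz, and $N_w=N-o(N)$ by the assumption on $\Lambda_n$. Put
\[
\bar u(y)=N_w^{-1}\sum_xw(x)\,u(x+y),\qquad\gamma_k=\bar u(\mathbf e_k)-\bar u(0).
\]
Since $f$ is nonnegative and convex, the sum in \eqref{boxes} is at least $N_wf(\bar u)$. For large $n$, \eqref{TV} gives $|\gamma|\le C_\eta$, with a constant independent of $\ell$ and $R$. For $y\in Q$ it also gives
\[
|\bar u(y+\mathbf e_k)-\bar u(y)-\gamma_k|\le N_w^{-1}\sum_x|w(x-y)-w(x)|\,|u(x+\mathbf e_k)-u(x)|\le C_\eta\ell/R .
\]
Hence, on $Q$, the function $\bar u-\bar u(0)$ is within $C_\eta\ell^2/R$ of the linear gauge $u_\gamma(y)=\gamma\cdot y$. By Lemma \ref{lem:Z}(i),
\[
f(\bar u)\ge f(u_\gamma)-C_\eta\ell^{D+2}/R .
\]
We insert this in \eqref{boxes}, and let $n\to\infty$ and then $R\to\infty$. The left side of \eqref{goal2} is thus at least
\[
\log\eta+(\ell+r_0)^{-D}\min_{|\gamma|\le C_\eta}f(u_\gamma).
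\]
As $\ell\to\infty$, the convex functions $\gamma\mapsto\ell^{-D}f(u_\gamma)$ converge pointwise to $U_\eta(z;\gamma)-\log\eta$, by Section \ref{sec:prel}. The convergence is therefore uniform on compact sets. Since $U_\eta(z;\gamma)\ge V(z)$ for all $\gamma$, we obtain \eqref{goal2}.\qed

\subsection{Proof of Corollary \ref{cor:amoeba}}

We indicate the strength of the potential by a superscript $\sigma\in[0,1]$. The potential is diagonal, so gauge transformations do not affect it. Its law is unchanged when all the $\xi_i$ are multiplied by a common phase. Averaging over this phase and using Lemma \ref{lem:Z}(iv) gives the first inequality in
\[
U^0_\eta(z;\gamma)\le U^\sigma_\eta(z;\gamma)\le U^0_\eta(z;\gamma)+C\sigma/\eta ,
\]
and Lemma \ref{lem:Z}(iii) gives the second. Here we apply both parts in finite volume and pass to the limit. The first inequality shows that $V^\sigma\ge V^0$. The second shows that $\limsup_{\sigma\downarrow0}V^\sigma(z)\le U^0_\eta(z;\gamma)$ for all $\eta$ and $\gamma$. Hence $V^\sigma\to V^0$ pointwise.

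At $\sigma=0$, the Fourier transform turns the operator with amplitudes $a_s\e^{\gamma\cdot s}$ into multiplication by $\sum_sa_s\e^{(\gamma+\ii\vartheta)\cdot s}$. Therefore $V^0=V_0$. The bounds in the proof of Lemma \ref{lem:girko} are uniform in $\sigma\le1$. By Fatou's lemma, the functions $V^\sigma$ are bounded in $L^2_{\rm loc}$ and the measures $(2\pi)^{-1}\nabla^2V^\sigma$ have bounded second moments. Thus $V^\sigma\to V_0$ in $L^1_{\rm loc}$, and the measures converge weakly.\qed

\end{document}
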